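\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\ACC}{\mathrm{ACC}^0}
\newcommand{\Dsim}{D^{\parallel}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the Multiparty Communication Complexity of\\ Majority of Majorities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Number On the Forehead (NOF) model with logarithmically many players. Babai, G\'al, Kimmel and Lokam proposed the majority of $n$ majorities, taken over blocks of large width, as a candidate for a function that stays hard for polylogarithmically many players. The earlier protocols for this function need more players than the width of a block.

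We show that the candidate fails. For every polynomial width, $O(\log n)$ players can compute it by a deterministic simultaneous protocol with $O(\log^2 n)$ bits. The number of players is optimal up to a constant factor.

This is a case of a general theorem. An integer-valued function of $L$-bit inputs whose nuclear norm is at most $B$ has such a protocol, of cost $O(\log^2(BL))$, once there are $C\log(BL)$ players. As a result, a few players can count the satisfied instances in a long list of Exact-$T$ problems over any finite abelian group. The classical simulation of $\ACC$ by NOF protocols also extends to circuits with a bottom layer of arbitrary threshold gates. The proof shows that a product of $k$ complex phases agrees modulo one, up to an exponentially small error, with a sum of terms each of which omits a player.
\end{abstract}

\section{Introduction}

In the Number On the Forehead (NOF) model of Chandra, Furst and Lipton \cite{CFL83}, $k$ players evaluate a function $F(x_1,\ldots,x_k)$, and player $i$ sees every argument other than $x_i$. Much of the interest in the model comes from circuit complexity. Every function in $\ACC$ has a protocol of polylogarithmic cost with polylogarithmically many players, even if the players must all speak at once \cite{Yao90,HG91,BT94}. A function that stays hard for that many players therefore lies outside $\ACC$. The lower bounds of Babai, Nisan and Szegedy \cite{BNS92} decay exponentially in $k$, and say nothing once $k$ exceeds the logarithm of the input length. This is known as the $\log n$ barrier.

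A natural plan is to pass the barrier with a function built from majority gates, since this would show that majority is not in $\ACC$. Arrange the input in a Boolean matrix with $k$ rows, one on each forehead, and cut it into $n$ blocks of $t$ columns. The function $\MAJ\circ\MAJ_t$ takes the majority of the $kt$ bits in each block, and then the majority of the $n$ results. Babai, G\'al, Kimmel and Lokam \cite{BGKL03} found an efficient protocol for $t=1$, and proposed wide blocks as the way around it. A typical choice is $t=\sqrt n$; see the account in \cite{Ham18}. Later protocols \cite{CS14,Ham18} handle narrow blocks only.

Our starting point is the work of Linial, Pitassi and Shraibman \cite{LPS} on high-dimensional permutations. Their basic example is the Exact-$T$ function $f^G_{k,T}$, which tests whether $x_1+\cdots+x_k=T$ in an abelian group $G$. They call for new protocols, and for a better understanding of the case $k>3$. A majority gate is a disjoint union of Exact-$T$ tests on the row sums. Thus $\MAJ\circ\MAJ_t$ reduces to \emph{counting} the satisfied instances in a long list of Exact-$T$ problems over a large group. We show that logarithmically many players can do this count almost for free.

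\subsection{Our Contributions}

\subsubsection{Upper Bounds}

Our main result is a protocol for every function of small nuclear norm. The nuclear norm $\nu(F)$ is the least total weight needed to write $F$ as a linear combination of products $u_1(x_1)\cdots u_k(x_k)$ with $|u_i|\le1$. Suppose that $F$ is integer-valued, that $\nu(F)\le B$, and that each input has $L$ bits. Theorem~\ref{thm:main} states that
\[
k\ge C\log(BL)\quad\Longrightarrow\quad \Dsim_k(F)=O(\log^2(BL)).
\]
Here $C$ is an absolute constant and $\Dsim_k$ is deterministic simultaneous communication complexity. The theorem has the following consequences.

\begin{itemize}
\item $\MAJ\circ\MAJ_t$ has a deterministic simultaneous protocol of cost $O(\log^2(nt))$ whenever $k\ge C'\log(nt)$. So it does not pass the $\log n$ barrier for any polynomial, or even quasipolynomial, width. The outer function may be any symmetric function, and the inner functions may be any symmetric or threshold functions (Corollary~\ref{cor:composed}).
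\item The satisfied instances among $m$ instances of $f^G_{k,T}$ can be counted at cost $O(\log^2(m\log|G|))$ by $O(\log(m\log|G|))$ players. The generalized inner product of length $n$ over a prime field $\F_q$ costs $O(\log^2(nq))$ with $O(\log(nq))$ players (Corollaries~\ref{cor:exact} and~\ref{cor:gip}).
\item $\ACC$ circuits with an additional bottom layer of symmetric and threshold gates have efficient deterministic simultaneous protocols with polylogarithmically many players. Depth-two threshold circuits with unrestricted weights have efficient randomized protocols with logarithmically many players (Theorems~\ref{thm:circuits} and~\ref{thm:thrthr}).
\end{itemize}

All of these rest on one approximation theorem. If $u_1,\ldots,u_k$ take values on the unit circle, then $\Re(u_1(x_1)\cdots u_k(x_k))$ agrees \emph{modulo one}, up to an error of $2^{-\Omega(k)}$, with a sum of functions each of which ignores some $x_i$ (Theorem~\ref{thm:phase}). The error does not depend on how many values the $u_i$ take. This is what removes the restriction on the width.

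\subsubsection{Lower Bounds}

The bound of \cite{BNS92} shows that the number of players in our protocols is optimal up to a constant factor. Below that threshold, Theorem~\ref{thm:tradeoff} determines the complexity of $\MAJ\circ\MAJ_t$ as $n2^{-\Theta(k)}$, up to a factor of $\log n$, for all $k$ from $O(\log\log t)$ on.

Our protocols also give NOF lower bounds a new use. A randomized lower bound of $\omega(\log^3n)$ for $\omega(\log n)$ players rules out polynomial-size depth-two threshold circuits (Corollary~\ref{cor:lower}).

The constant $C$ that we obtain is very large, and we have not tried to reduce it. Our results concern a growing number of players, and do not improve the three-player bounds of \cite{LPS}.

\subsection{Related Work}

The first protocol to exploit $\log n$ players is Grolmusz's protocol for the generalized inner product \cite{Gro94}. Babai, G\'al, Kimmel and Lokam \cite{BGKL03} gave simultaneous protocols for a symmetric function of compressible inner functions of width one. Ada, Chattopadhyay, Fawzi and Nguyen \cite{ACFN15} allowed an arbitrary inner function of width one. Chattopadhyay and Saks \cite{CS14} treated arbitrary inner functions of width $t$, using more than $2^t$ players and either interaction or public coins. Hamoudi \cite{Ham18} obtained deterministic simultaneous protocols of polylogarithmic cost for $\MAJ\circ\MAJ_t$ with constant $t$.

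These arguments need at least as many players as there are values that one row of a block can contribute. For majority one may replace each row by its weight, which still leaves $t+1$ values. To our knowledge, no efficient protocol with polylogarithmically many players was known for $t=n^{\Omega(1)}$.

We borrow several ideas. H{\aa}stad and Goldmann \cite{HG91} observed that a polynomial of degree less than $k$ splits into parts that single players can evaluate. Lemma~\ref{lem:periodic} is a form of the classical divisibility of alternating binomial sums, and we use it as modulus amplification is used in \cite{Yao90,BT94}. Approximation modulo one was introduced to the study of $\ACC$ by Bhrushundi, Hosseini, Lovett and Rao \cite{BHLR19}, under the name of torus polynomials. The randomized argument that motivates Section~\ref{sec:phase} is akin to the probabilistic polynomials of Alman and Williams \cite{AW15}. The sampling step in our protocol follows Bruck and Smolensky \cite{BS92}, and the search in Theorem~\ref{thm:thrthr} follows Nisan's protocol for one threshold gate \cite{Nis93}. For the role of the nuclear norm in two-party communication, see \cite{LS09}.

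\medskip
\noindent{\bf Organization.} Section 2 defines the model and estimates the nuclear norm of the gates that we use. Section 3 proves the approximation theorem. Section 4 gives the protocols, and Section 5 discusses lower bounds. Section 6 lists open problems.

\section{Basics}

We write $\log$ for the logarithm to base 2, and $\ee(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. The distance from a real number $y$ to the nearest integer is denoted by $\|y\|$.

\subsection{N\relax OF Communication Complexity}

Let $X_1,\ldots,X_k$ be finite sets and let $F$ be a function on $X=X_1\times\cdots\times X_k$. On input $x$, player $i$ sees $x^{-i}$, the tuple $x$ with its $i$-th entry deleted. In a general protocol the players take turns writing on a blackboard, whose final contents must determine $F(x)$. The least worst-case number of bits written by a deterministic protocol is $D_k(F)$.

In a \emph{simultaneous} protocol each player sends one message, depending only on what that player sees, to a referee who sees no input. The referee must output $F(x)$. The least total length of the messages in a deterministic simultaneous protocol is $\Dsim_k(F)$. Clearly $D_k(F)\le\Dsim_k(F)$. Randomized protocols use public coins and may err with probability $1/3$ on each input.

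\begin{definition}
A function $\Phi:X\to\R$ is a \emph{cylinder sum} if $\Phi(x)=\sum_{i=1}^k\phi_i(x^{-i})$ for some real-valued functions $\phi_1,\ldots,\phi_k$.
\end{definition}

Cylinder sums form a linear space. It contains every function that is independent of at least one coordinate.

\subsection{The Nuclear Norm}

\begin{definition}
The \emph{nuclear norm} $\nu(F)$ of $F:X\to\C$ is the minimum of $\sum_j|c_j|$ over all finite representations
\[
F(x)=\sum_jc_j\prod_{i=1}^ku_{ij}(x_i),\qquad c_j\in\C,\quad |u_{ij}(x_i)|\le1 .
\]
\end{definition}

The minimum is attained, by compactness. The definition gives at once
\[
\max|F|\le\nu(F),\qquad \nu(F+F')\le\nu(F)+\nu(F'),\qquad \nu(FF')\le\nu(F)\nu(F').
\]
Fixing some of the coordinates does not increase the norm.

\begin{lemma}\label{lem:fourier}
Let $G$ be a finite abelian group, let $a_i:X_i\to G$ and $g:G\to\C$, and put $F(x)=g(a_1(x_1)+\cdots+a_k(x_k))$.
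\begin{enumerate}
\item If $g$ is the indicator of one element, then $\nu(F)\le1$.
\item If $|g|\le1$, then $\nu(F)\le\sqrt{|G|}$.
\item If $G=\Z_M$ and $g$ is the indicator of an interval, then $\nu(F)\le2+\ln M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=\sum_\chi\hat g(\chi)\chi$ in terms of the characters of $G$. Since $\chi(\sum_ia_i)=\prod_i\chi(a_i)$, we have $\nu(F)\le\sum_\chi|\hat g(\chi)|$. In the first case every coefficient has modulus $1/|G|$. The second case follows from Parseval's identity and the Cauchy--Schwarz inequality. In the third case $|\hat g(0)|\le1$, and summing a geometric series gives, for $0<\xi<M$,
\[
|\hat g(\xi)|\le\frac1{M\sin(\pi\xi/M)}\le\frac1{2\min(\xi,M-\xi)} .
\]
These bounds add up to at most $2+\ln M$.
\end{proof}

A \emph{symmetric gate} is a Boolean function of the sum of its input bits. A \emph{threshold gate} compares a real linear form in its input bits with a constant.

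\begin{lemma}\label{lem:gate}
A symmetric or threshold gate with $w\ge1$ inputs has nuclear norm $O(w^2)$, however its input bits are distributed among the players.
\end{lemma}

\begin{proof}
For a symmetric gate use part 2 of Lemma~\ref{lem:fourier} with $G=\Z_{w+1}$. Every threshold gate with $w$ inputs can be realized with integer weights of absolute value $2^{O(w\log(w+1))}$ \cite{MTT61}. Its linear form then ranges within $M=2^{O(w\log(w+1))}$ consecutive integers, and part 3 applies.
\end{proof}

\section{Products of Phases and Cylinder Sums}\label{sec:phase}

\begin{theorem}\label{thm:phase}
Let $C_0=2^{39}$, let $0<\eta\le1/2$, and let $k\ge C_0\log(1/\eta)$. Let $c\in\C$ satisfy $|c|\le1$, and let $u_i:X_i\to\C$ satisfy $|u_i|=1$ everywhere. Then there is a cylinder sum $\Phi$ such that for every $x\in X$,
\[
\Bigl\|\Re\Bigl(c\prod_{i=1}^ku_i(x_i)\Bigr)-\Phi(x)\Bigr\|\le\eta .
\]
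\end{theorem}

We first explain the idea. Write $u_i=\ee(\theta_i)$ with $|\theta_i|\le1/2$. If $|\sum_i\theta_i|$ is a small fraction of $k$, then $\ee(\sum_i\theta_i)$ is exponentially close to its Taylor polynomial of degree $k-1$. Each monomial of this polynomial omits a player. Public coins can bring about this situation, by rotating each $u_i$ at random. No fixed real approximation can work on all inputs, however. For example, the parity of $k$ signs is orthogonal to every cylinder sum.

So we split each phase into a $p$-th root of unity and a remainder close to 1. The remainders are handled by truncating an expansion over the complex numbers. This leaves terms whose remainder part omits half of the players. Their dependence on the roots of unity is periodic, and the omitted players remove it modulo a power of $p$. Each batch of $O(p)$ players multiplies the number of terms by a constant independent of $p$, and improves the precision by a factor of $p$. For a large enough constant $p$, the second effect wins.

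\subsection{Periodic Functions}

\begin{lemma}\label{lem:periodic}
Let $p$ be a prime, let $d\ge1$ be an integer, and let $f:\Z\to\Z$ have period $p$. Let $J$ be a finite set with $|J|\ge pd$. Then for all integers $y$ and $(a_i)_{i\in J}$,
\[
f\Bigl(y+\sum_{i\in J}a_i\Bigr)\equiv\sum_{I\subsetneq J}(-1)^{|J|-|I|+1}f\Bigl(y+\sum_{i\in I}a_i\Bigr)\pmod{p^d}.
\]
\end{lemma}

\begin{proof}
The ring $\mathcal R=\Z[\tau]/(\tau^p-1)$ acts on integer-valued functions of period $p$ by $(\tau f)(y)=f(y+1)$. The difference between the two sides is the value at $y$ of $\prod_{i\in J}(\tau^{a_i}-1)f$. Each factor $\tau^{a_i}-1$ is a multiple of $\tau-1$ in $\mathcal R$. Since $(\tau-1)^p\equiv\tau^p-1\pmod p$ as polynomials, we have $(\tau-1)^p\in p\mathcal R$. Hence the product of the $|J|\ge pd$ factors lies in $p^d\mathcal R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:phase}}

Fix a prime $p$ with $2^{35}<p<2^{36}$, and set
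\[
h=\lfloor p/16\rfloor,\qquad d=\lceil\log(2/\eta)\rceil,\qquad m=34d .
\]
Then $16h\le p\le17h$. Also $d\le3\log(1/\eta)$, so $mh\le102\cdot2^{32}\log(1/\eta)\le k$.

We may assume that $k=mh$. Otherwise, fix the last $k-mh$ coordinates and absorb their factors into $c$. The cylinder sums obtained for the various fixings together form a cylinder sum on $X$.

Divide the players into $m$ teams $P_1,\ldots,P_m$ of size $h$. Write
\[
u_i(x_i)=\ee\Bigl(\frac{\kappa_i(x_i)}p+\psi_i(x_i)\Bigr),\qquad \kappa_i(x_i)\in\Z,\quad|\psi_i(x_i)|\le\frac1{2p},
\]
and define
\[
K=\sum_{i=1}^k\kappa_i(x_i),\qquad V_\ell=\ee\Bigl(\sum_{i\in P_\ell}\psi_i(x_i)\Bigr),\qquad W_S=\prod_{\ell\in S}(V_\ell-1)\quad(S\subseteq[m]).
\]
The function $W_S$ depends only on the inputs of the teams in $S$. Expanding the product $\prod_\ell(1+(V_\ell-1))$ gives
\begin{equation}\label{eq:expand}
\Re\Bigl(c\prod_{i=1}^ku_i(x_i)\Bigr)=\sum_{S\subseteq[m]}\Re\bigl(c\,\ee(K/p)\,W_S\bigr).
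\end{equation}

\medskip
\noindent{\bf Step I: Discarding the large sets.}
We have $|V_\ell-1|\le\pi h/p\le\pi/16$. So the terms of \eqref{eq:expand} with $|S|>m/2$ have total absolute value at most
\[
2^m(\pi/16)^{m/2}=(\pi/4)^{17d}\le2^{-d}.
\]

\medskip
\noindent{\bf Step II: Rounding.}
For $|S|\le m/2$ and $y\in\Z$, define
\[
f_S(y)=\bigl\lfloor p^d\Re\bigl(c\,\ee(y/p)\,W_S\bigr)\bigr\rfloor .
\]
This is an integer-valued function of $y$ with period $p$. It is determined by the inputs of the teams in $S$. Replacing the term of $S$ in \eqref{eq:expand} by $p^{-d}f_S(K)$ changes it by less than $p^{-d}$. The total change is at most $2^{34d}p^{-d}\le2^{-d}$. Together with Step I, this gives
\begin{equation}\label{eq:rounded}
\Bigl|\Re\Bigl(c\prod_{i=1}^ku_i(x_i)\Bigr)-p^{-d}\sum_{|S|\le m/2}f_S(K)\Bigr|\le2\cdot2^{-d}\le\eta .
\end{equation}

\medskip
\noindent{\bf Step III: Reducing modulo one.}
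Fix $S$ with $|S|\le m/2$, and let $J$ be the set of players whose teams are not in $S$. Then
\[
|J|\ge mh/2=17dh\ge pd .
\]
Apply Lemma~\ref{lem:periodic} to $f_S$, with $y=\sum_{i\notin J}\kappa_i(x_i)$ and $a_i=\kappa_i(x_i)$. We get $f_S(K)\equiv\Phi_S(x)\pmod{p^d}$, where
\[
\Phi_S(x)=\sum_{I\subsetneq J}(-1)^{|J|-|I|+1}f_S\Bigl(\sum_{i\notin J}\kappa_i(x_i)+\sum_{i\in I}\kappa_i(x_i)\Bigr).
\]
The function $f_S$ does not depend on the input of any player in $J$. The term indexed by $I$ is therefore independent of $x_i$ for every $i$ in the nonempty set $J\setminus I$. So $\Phi_S$ is a cylinder sum, and so is
\[
\Phi=p^{-d}\sum_{|S|\le m/2}\Phi_S .
\]
At every input, $\Phi$ differs from $p^{-d}\sum_{|S|\le m/2}f_S(K)$ by an integer. The theorem now follows from \eqref{eq:rounded}. \qed

\section{Upper Bounds}

\subsection{A Protocol for Functions of Small Norm}

Only the first $r$ players will speak. All of them see the inputs of the other players, so it is enough to bound the norm after those inputs are fixed. For $z\in X_{r+1}\times\cdots\times X_k$, write $F_z(x_1,\ldots,x_r)=F(x_1,\ldots,x_r,z)$.

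\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $B,L\ge2$ be integers and let $k\ge r\ge C\log(BL)$. Let $F:X_1\times\cdots\times X_k\to\Z$, where $|X_i|\le2^L$ for $i\le r$, and suppose that $\nu(F_z)\le B$ for every $z$. Then $F$ has a deterministic simultaneous protocol in which each of the first $r$ players sends $O(\log(Br))$ bits and the others are silent.

In particular, if $\nu(F)\le B$, all inputs have at most $L$ bits, and $k\ge C\log(BL)$, then $\Dsim_k(F)=O(\log^2(BL))$.
\end{theorem}

\begin{proof}
Fix $z$. We first approximate $F_z$ by a short sum of products of phases.

Take a representation that shows $\nu(F_z)\le B$. By absorbing the argument of $c_j$ into $u_{1j}$, and adding a zero product if needed, we may assume that $c_j\ge0$ and $\sum_jc_j=B$. Every point of the unit disc is the midpoint of two points of the unit circle. So each $u_{ij}$ is the average of two functions of modulus one. Since $F_z$ is real, it follows that
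\[
F_z(x)=\mathbb E\Bigl[B\Re\prod_{i=1}^rU_i(x_i)\Bigr]
\]
for some distribution on tuples $(U_1,\ldots,U_r)$ of functions of modulus one.

Draw $N=128B^2(Lr+1)$ independent tuples. By Hoeffding's inequality, at a given $x$ the empirical mean differs from $F_z(x)$ by more than $1/8$ with probability at most
\[
2\exp\bigl(-N/(128B^2)\bigr)<2^{-Lr}.
\]
There are at most $2^{Lr}$ inputs. Hence some choice of the tuples satisfies
\begin{equation}\label{eq:sample}
\Bigl|F_z(x)-\sum_{j=1}^N\frac BN\Re\prod_{i=1}^rU_{ij}(x_i)\Bigr|\le\frac18\qquad\text{for all }x .
\end{equation}

Let $Q=2B+1$ and $\eta=1/(8NQ)$. Then $\log(1/\eta)\le13+3\log B+\log L+\log r$. If $C$ is large enough, the assumption $r\ge C\log(BL)$ gives $r\ge C_0\log(1/\eta)$. Divide \eqref{eq:sample} by $Q$, and apply Theorem~\ref{thm:phase} to each of the $N$ terms with $c=B/(NQ)$. Adding the results gives functions $\phi^z_1,\ldots,\phi^z_r$ such that
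\begin{equation}\label{eq:modone}
\Bigl\|\frac{F_z(x)}Q-\sum_{i=1}^r\phi_i^z(x^{-i})\Bigr\|\le\frac1{8Q}+N\eta=\frac1{4Q}\qquad\text{for all }x .
\end{equation}
The players agree in advance on such functions for every $z$. The protocol is as follows.

\begin{enumerate}
\item Each player $i\le r$ sees $z$ and $x^{-i}$, and computes $\phi_i^z(x^{-i})$.
\item The player rounds this number to the nearest multiple of $1/(4rQ)$, and sends the result modulo one.
\item The referee adds the messages, obtaining a number $\sigma$, and outputs an integer $v\in[-B,B]$ that minimizes $\|v/Q-\sigma\|$.
\end{enumerate}

Each message has $\lceil\log(4rQ)\rceil$ bits. The rounding changes the sum by at most $1/(8Q)$, so \eqref{eq:modone} gives $\|F_z(x)/Q-\sigma\|\le3/(8Q)$. The points $v/Q$ with $-B\le v\le B$ are at distance at least $1/Q$ from one another modulo one, and $|F_z(x)|\le B$. The referee therefore outputs $F_z(x)$. Note that the referee does not need to know $z$.

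For the last statement, take $r=\lceil C\log(BL)\rceil$.
\end{proof}

\begin{remark}\label{rem:random}
With public coins, $r\ge C\log B$ players suffice, whatever the length of the inputs. The players use the coins to draw $N=256B^2$ tuples. The inequality in \eqref{eq:sample} then holds at the actual input with probability at least $1-2\exp(-2)>2/3$, and the rest of the protocol is the same.
\end{remark}

\subsection{Majority of Majorities}

Let the input be a $k\times nt$ Boolean matrix with row $i$ on the forehead of player $i$. Let $A_1,\ldots,A_n$ be its blocks of width $t$.

\begin{corollary}\label{cor:composed}
There is an absolute constant $C'$ for which the following holds. Let $n\ge2$, let $f:\{0,1\}^n\to\{0,1\}$ be symmetric, and let each of $g_1,\ldots,g_n$ be a symmetric or threshold function of $kt$ bits. If $k\ge C'\log(nt)$, then
\[
\Dsim_k\bigl(f(g_1(A_1),\ldots,g_n(A_n))\bigr)=O(\log^2(nt)).
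\]
In particular this holds for $\MAJ\circ\MAJ_t$.
\end{corollary}

\begin{proof}
It suffices to compute $F=\sum_jg_j(A_j)$. Put $r=\lceil C'\log(nt)\rceil$. Once the last $k-r$ rows are fixed, each $g_j$ is a symmetric or threshold function of $rt$ bits. By Lemma~\ref{lem:gate} we may take $B=O(n(rt)^2)$ and $L=nt$. Then $\log(BL)\le3\log(nt)+2\log r+O(1)$, which is at most $r/C$ if $C'$ is large enough. Apply Theorem~\ref{thm:main}.
\end{proof}

The corollary also covers the variant in which each row of a block is read as a $t$-bit integer, and $g_j$ compares the sum of these $k$ integers with a threshold.

\subsection{Exact-$T$ and Inner Products}

\begin{corollary}\label{cor:exact}
Let $G$ be a finite abelian group and let $T_1,\ldots,T_m\in G$. Let player $i$ have $(x_{i1},\ldots,x_{im})\in G^m$ on the forehead, and suppose that $L=m\lceil\log|G|\rceil\ge2$. If $k\ge2C\log L$, then the number of indices $j$ with $\sum_ix_{ij}=T_j$ can be computed by a deterministic simultaneous protocol of cost $O(\log^2L)$.
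\end{corollary}

\begin{proof}
By part 1 of Lemma~\ref{lem:fourier}, this count has nuclear norm at most $m\le L$. Apply Theorem~\ref{thm:main} with $B=L$.
\end{proof}

For $m=1$, this gives $D_k(f^G_{k,T})=O((\log\log|G|)^2)$ for every finite abelian group $G$, as soon as $k$ exceeds a constant multiple of $\log\log|G|$.

\begin{corollary}\label{cor:gip}
Let $q$ be a prime and let $n\ge2$. If $k\ge C'\log(nq)$, for a suitable absolute constant $C'$, then the function $\sum_{j=1}^n\prod_{i=1}^kx_{ij}$ over $\F_q$ has a deterministic simultaneous protocol of cost $O(\log^2(nq))$.
\end{corollary}

\begin{proof}
Let $g(y)\in\{0,\ldots,q-1\}$ be the representative of $y\in\F_q$. Expand $g$ on $\F_q^*$ in multiplicative characters, and extend each character by $\chi(0)=0$. Since $g(0)=0$, the identity
\[
g\Bigl(\prod_ix_i\Bigr)=\sum_\chi\hat g(\chi)\prod_i\chi(x_i)
\]
holds on all of $\F_q^k$. As in Lemma~\ref{lem:fourier}, we have $\sum_\chi|\hat g(\chi)|\le q^{3/2}$. So the integer $\sum_jg(\prod_ix_{ij})$ has nuclear norm at most $nq^{3/2}$. The players compute it by Theorem~\ref{thm:main}, and the referee reduces it modulo $q$.
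\end{proof}

\subsection{Circuits with Threshold Gates}

The size $s\ge2$ of a circuit is its number of wires. Its variables may be divided among the players in any way. We ignore variables that are not read, so each player holds at most $s$ bits. A \emph{bottom gate} is one that reads only variables and their negations. We regard a variable that feeds a higher gate as a trivial bottom gate.

We use the theorem of Beigel and Tarui \cite{BT94} in the following form. For each fixed depth and modulus there is a constant $a$ with this property. Every $\ACC$ circuit of size $s$ with that depth and modulus computes a function $\varphi(P(y))$, where $\varphi:\Z\to\{0,1\}$ and $P$ is an integer polynomial of degree $O(\log^as)$ whose coefficients have absolute values summing to $2^{O(\log^as)}$.

\begin{theorem}\label{thm:circuits}
Let $f$ be computed by a circuit of size $s$ whose bottom gates are symmetric gates and threshold gates.
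\begin{enumerate}
\item If the rest of the circuit is a single symmetric gate, then $\Dsim_k(f)=O(\log^2s)$ for all $k\ge C'\log s$, where $C'$ is an absolute constant.
\item If the rest is an $\ACC$ circuit, then $\Dsim_k(f)=O(\log^{2b}s)$ for all $k\ge C'\log^bs$, where $b$ and $C'$ depend only on its depth and modulus.
\end{enumerate}
\end{theorem}

\begin{proof}
Each bottom gate $g_j$ has norm $O(s^2)$, by Lemma~\ref{lem:gate}. In the first case, $f$ is determined by a sum of at most $s$ bottom gates, which has norm $O(s^3)$. In the second case, $f$ is determined by $P(g_1,g_2,\ldots)$, with $P$ as above. The norm is subadditive and submultiplicative, so this function has norm $2^{O(\log^{a+1}s)}$. In both cases apply Theorem~\ref{thm:main} with $L=s$.
\end{proof}

A threshold gate at the top may have exponentially large weights. We deal with these by hashing.

\begin{theorem}\label{thm:thrthr}
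Let $f$ be computed by a depth-two circuit of size $s$ with a threshold gate at the top, and symmetric and threshold gates at the bottom. For all $k\ge C'\log s$, where $C'$ is an absolute constant, $f$ has a randomized protocol of cost $O(\log^3s)$.
\end{theorem}

\begin{proof}
By \cite{MTT61}, we may assume that $f=1$ exactly when $Y=\sum_{j=0}^sw_jg_j$ is nonnegative. Here $g_0=1$, the other $g_j$ are bottom gates, and the $w_j$ are integers with $|w_j|<2^H$ for some $H=O(s\log s)$. Put $R=s+1$ and
\[
Y_\ell=\sum_j\lfloor w_j/2^\ell\rfloor g_j\qquad(0\le\ell\le H).
\]
Then $Y_0=Y$ and $|Y_H|\le R$, and
\[
0\le Y/2^\ell-Y_\ell\le R,\qquad 0\le Y_\ell-2Y_{\ell+1}\le R .
\]
Call $\ell$ \emph{small} if $|Y_\ell|\le R$.

Fix an input. The integers $Y_\ell-v$ with $0\le\ell\le H$ and $|v|\le R$ number $O(HR)$, and each nonzero one has $O(H)$ prime factors. So $O(s^4)$ primes in all divide a nonzero one. The players choose $q$ at random among the first $As^4$ primes greater than $6R$, where $A$ is a large constant. With probability at least $2/3$, the prime $q$ divides none of these nonzero integers. Assume that this happens. Then the residue of $Y_\ell$ modulo $q$ tells whether $\ell$ is small. It also determines $Y_\ell$ whenever $|Y_\ell|$ is known to be at most $3R$.

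We have $q\le s^{O(1)}$. Reducing the coefficients of $Y_\ell$ modulo $q$ therefore gives an integer-valued function of norm $s^{O(1)}$. By Theorem~\ref{thm:main}, the players can find $Y_\ell\bmod q$ with $O(\log^2s)$ bits.

If $0$ is small, they learn $Y$ and are done. Otherwise, since $H$ is small, a binary search with $O(\log s)$ steps finds an index $\ell$ that is not small while $\ell+1$ is small. Then $R<|Y_\ell|\le3R$. So the players know $Y_\ell$, and $Y$ has the same sign as $Y_\ell$.
\end{proof}

\section{Lower Bounds}

\subsection{How Many Players Are Needed}

Babai, Nisan and Szegedy \cite{BNS92} proved that the generalized inner product $\sum_{j=1}^n\prod_{i=1}^ky_{ij}\bmod2$ has $D_k=\Omega(n/4^k)$. The integer sum has nuclear norm at most $n$. So Theorem~\ref{thm:main} cannot hold with $o(\log(BL))$ players.

Some dependence on $L$ is needed as well, in contrast with Remark~\ref{rem:random}. Indeed, Exact-$T$ functions have norm at most 1, and their deterministic complexity is unbounded for every fixed $k$ \cite{CFL83,LPS}.

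For majority of majorities we can describe the transition from hard to easy. We let $\MAJ$ output 1 when more than half of its inputs are 1.

\begin{theorem}\label{thm:tradeoff}
There are absolute constants $c,C'>0$ such that for all $n,t\ge2$ and $C'\log\log(4t)\le k\le\log n$,
\[
\Omega\Bigl(\frac n{4^k\log n}\Bigr)\le D_k(\MAJ\circ\MAJ_t)\le\Dsim_k(\MAJ\circ\MAJ_t)\le O\Bigl(\frac n{2^{ck}}\Bigr).
\]
The lower bound holds for every $k\ge2$.
\end{theorem}

\begin{proof}
For the lower bound, take an input $(y_{ij})$ to the generalized inner product of length $n'=\lfloor n/2\rfloor$. For $j\le n'$, put $y_{1j},\ldots,y_{kj}$ in the first column of block $j$. Fill the rest of the block with constants, of which exactly $\lfloor kt/2\rfloor+1-k$ are ones. This is possible because $t\ge2$. The majority of the block is then $\prod_iy_{ij}$.

Make each remaining block all zeros or all ones. By varying the number of blocks of ones, we can compare $\sum_j\prod_iy_{ij}$ with any threshold from $1$ to $n'$. A binary search finds this sum with $O(\log n)$ runs of a protocol for $\MAJ\circ\MAJ_t$. The lower bound follows from \cite{BNS92}.

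For the upper bound, divide the blocks into batches of at most $b=\lceil2^{k/(4C)}\rceil$ blocks. In each batch we count the blocks whose majority is 1. This count depends only on the weights of the rows of the blocks, so we may take $L=b\lceil\log(t+1)\rceil$. By part 3 of Lemma~\ref{lem:fourier}, we may take $B=\lceil b(2+\ln(kt+1))\rceil$. Thus
\[
\log(BL)\le\frac k{2C}+O(\log\log(4t)+\log k)\le\frac kC
\]
if $C'$ is large enough. Theorem~\ref{thm:main} with $r=k$ handles a batch with $O(k^2)$ bits. The total cost is $O(k^2n/b)=O(n2^{-k/(8C)})$.
\end{proof}

Together with Corollary~\ref{cor:composed}, this shows that for $2\le t\le n^{O(1)}$, the number of players at which $\MAJ\circ\MAJ_t$ acquires polylogarithmic complexity is $\Theta(\log n)$.

\subsection{Consequences for Circuits}

Theorems~\ref{thm:circuits} and~\ref{thm:thrthr} immediately give the following.

\begin{corollary}\label{cor:lower}
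Let $f_n:\{0,1\}^n\to\{0,1\}$, with the variables divided among $k(n)=\omega(\log n)$ players. Consider depth-two circuits of polynomial size whose bottom gates are symmetric gates and threshold gates.
\begin{enumerate}
\item If $\Dsim_k(f_n)=\omega(\log^2n)$, then $f_n$ has no such circuits with a symmetric top gate.
\item If the randomized complexity of $f_n$ is $\omega(\log^3n)$, then $f_n$ has no such circuits with a threshold top gate.
\end{enumerate}
\end{corollary}

\section{Conclusion and Open Problems}

One layer of symmetric and threshold gates, even with an $\ACC$ circuit above it, cannot produce a function that passes the $\log n$ barrier. Other proposed hard functions are not affected by our results. These include iterated matrix multiplication \cite{Raz00}, interleaved group products \cite{GV19} and pointer jumping \cite{BrS15}.

\begin{question}
Does every polynomial-size threshold circuit of constant depth have a protocol of polylogarithmic cost with polylogarithmically many players?
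\end{question}

Implications:
\begin{itemize}
\item A positive answer would show that NOF lower bounds cannot separate $\mathrm{TC}^0$ from $\ACC$ in the way described in the introduction, and that passing the barrier yields lower bounds against $\mathrm{TC}^0$.
\item A negative answer would show that majority is not in $\ACC$.
\end{itemize}

A first step would be to allow interactions between pairs of players in Theorem~\ref{thm:phase}.

\begin{question}
Does Theorem~\ref{thm:phase} hold for products $\prod_{i<j}u_{ij}(x_i,x_j)$ of functions of modulus one, if $k$ is a large enough polynomial in $\log(1/\eta)$?
\end{question}

\begin{question}
Does Corollary~\ref{cor:exact} extend to the permutations $f^G_{k,T}$ of non-abelian groups, with polylogarithmically many players?
\end{question}

\begin{question}
Can the protocol of Theorem~\ref{thm:thrthr} be made deterministic?
\end{question}

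\begin{thebibliography}{99}

\bibitem{ACFN15} A.~Ada, A.~Chattopadhyay, O.~Fawzi and P.~Nguyen. The NOF multiparty communication complexity of composed functions. \emph{Computational Complexity} 24, 2015.

\bibitem{AW15} J.~Alman and R.~Williams. Probabilistic polynomials and Hamming nearest neighbors. In \emph{FOCS}, 2015.

\bibitem{BGKL03} L.~Babai, A.~G\'al, P.~G.~Kimmel and S.~V.~Lokam. Communication complexity of simultaneous messages. \emph{SIAM J. Comput.} 33, 2003.

\bibitem{BNS92} L.~Babai, N.~Nisan and M.~Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. \emph{J. Comput. System Sci.} 45, 1992.

\bibitem{BT94} R.~Beigel and J.~Tarui. On ACC. \emph{Computational Complexity} 4, 1994.

\bibitem{BHLR19} A.~Bhrushundi, K.~Hosseini, S.~Lovett and S.~Rao. Torus polynomials: an algebraic approach to ACC lower bounds. In \emph{ITCS}, 2019.

\bibitem{BrS15} J.~Brody and M.~Sanchez. Dependent random graphs and multiparty pointer jumping. arXiv:1506.01083, 2015.

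\bibitem{BS92} J.~Bruck and R.~Smolensky. Polynomial threshold functions, $AC^0$ functions, and spectral norms. \emph{SIAM J. Comput.} 21, 1992.

\bibitem{CFL83} A.~K.~Chandra, M.~L.~Furst and R.~J.~Lipton. Multi-party protocols. In \emph{STOC}, 1983.

\bibitem{CS14} A.~Chattopadhyay and M.~Saks. The power of super-logarithmic number of players. In \emph{APPROX/RANDOM}, 2014.

\bibitem{GV19} W.~T.~Gowers and E.~Viola. Interleaved group products. \emph{SIAM J. Comput.} 48, 2019.

\bibitem{Gro94} V.~Grolmusz. The BNS lower bound for multi-party protocols is nearly optimal. \emph{Information and Computation} 112, 1994.

\bibitem{Ham18} Y.~Hamoudi. Simultaneous multiparty communication protocols for composed functions. In \emph{MFCS}, 2018.

\bibitem{HG91} J.~H{\aa}stad and M.~Goldmann. On the power of small-depth threshold circuits. \emph{Computational Complexity} 1, 1991.

\bibitem{LPS} N.~Linial, T.~Pitassi and A.~Shraibman. On the communication complexity of high-dimensional permutations. arXiv:1706.02207, 2017.

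\bibitem{LS09} N.~Linial and A.~Shraibman. Lower bounds in communication complexity based on factorization norms. \emph{Random Structures \& Algorithms} 34, 2009.

\bibitem{MTT61} S.~Muroga, I.~Toda and S.~Takasu. Theory of majority decision elements. \emph{J. Franklin Institute} 271, 1961.

\bibitem{Nis93} N.~Nisan. The communication complexity of threshold gates. In \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, Vol.~1, 1993.

\bibitem{Raz00} R.~Raz. The BNS-Chung criterion for multi-party communication complexity. \emph{Computational Complexity} 9, 2000.

\bibitem{Yao90} A.~C.-C.~Yao. On ACC and threshold circuits. In \emph{FOCS}, 1990.

\end{thebibliography}

\end{document}
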